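\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage[utf8]{inputenc}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\F}{\mathcal{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}

\title{A polynomial Erd\H{o}s--Hajnal exponent\\ for graphs of bounded VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A class of graphs has bounded VC-dimension exactly when some fixed bipartite graph never occurs in it between two disjoint vertex sets. If a biclique is forbidden as well, one obtains an induced Tur\'an problem, and the gap between its exponent and $2$ is known to be of order $1/d$ for VC-dimension $d$. Without a forbidden biclique, the corresponding question is how large a clique or an independent set must be. Nguyen, Scott, and Seymour showed that there is one on $n^{\eta(d)}$ vertices for some $\eta(d)>0$. The known lower bounds on $\eta(d)$ are exponentially small in $d$, whereas random graphs give only $\eta(d)=O(1/d)$.

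We show that the correct dependence is polynomial: every $n$-vertex graph of VC-dimension at most $d$ has a clique or an independent set on at least $n^{c/d^3}$ vertices, where $c>0$ is an absolute constant. It follows that such a graph has a set of $\epsilon^{O(d^3)}n$ vertices with edge density at most $\epsilon$ or at least $1-\epsilon$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G$ be a graph and $H$ a bipartite graph. A {\it bi-induced copy} of $H$ in $G$ is a pair of disjoint vertex sets $A,B$ such that the edges between $A$ and $B$ form $H$, with $A$ and $B$ as its parts. Edges inside $A$ and inside $B$ are unrestricted. When $G$ is bipartite and $A,B$ lie in opposite parts, this is simply an induced copy. A vertex set $T$ is {\it shattered} if each of its subsets equals $N(x)\cap T$ for some vertex $x$, and the {\it VC-dimension} of $G$ is the largest size of a shattered set. Forbidding a bi-induced copy of some fixed graph and bounding the VC-dimension are equivalent restrictions on a class of graphs.\\

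There are two basic extremal questions about such graphs. The first is how many edges they can have when a biclique $K_{t,t}$ is also forbidden. Fox, Pach, Sheffer, Suk, and Zahl \cite{FPSSZ} gave the bound $O(n^{2-1/d})$ for bipartite graphs of VC-dimension at most $d$. Janzer and Pohoata \cite{JP} improved it to $o(n^{2-1/d})$ for $d\geq 3$, and Axenovich and Zimmermann \cite{AZ} derived this from a more general induced Tur\'an theorem. Random graphs show that the saving $1/d$ in the exponent has the right order of magnitude.

The second question, also discussed in \cite{AZ}, needs no forbidden biclique. Call a vertex set {\it homogeneous} if it is a clique or an independent set. Let $\eta(d)$ be the supremum of all $\eta$ such that every $n$-vertex graph of VC-dimension at most $d$ has a homogeneous set on at least $n^{\eta}$ vertices. That $\eta(d)>0$ is a special case of the Erd\H{o}s--Hajnal conjecture \cite{EH}. It was conjectured by Fox, Pach, and Suk \cite{FPS} and proved by Nguyen, Scott, and Seymour \cite{NSS}. In contrast to the first question, it was not known whether $\eta(d)$ decays polynomially or exponentially. To our knowledge, the best lower bound is the single-exponential one of Sun, Wang, and Zeng \cite{SWZ}, while random graphs give $\eta(d)=O(1/d)$. We show that the decay is polynomial.\\

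A {\it cograph} is a graph built from single vertices by taking disjoint unions and complete joins.

\begin{theorem}\label{thm:main}
Let $d$ be a positive integer. Every $n$-vertex graph of VC-dimension at most $d$ contains an induced cograph on at least $n^{1/(10^5d^3)}$ vertices, and hence a homogeneous set on at least $n^{1/(2\cdot 10^5d^3)}$ vertices. Consequently, for $d\geq 3$,
$$\frac{1}{2\cdot 10^5\, d^3}\leq \eta(d)\leq \frac{4}{d}.$$
\end{theorem}

The upper bound is the standard random construction, included for comparison. We have not tried to optimize the constants. In terms of a forbidden bipartite graph, the theorem reads as follows.

\begin{corollary}\label{cor:H}
There is an absolute constant $c>0$ with the following property. Let $H$ be a bipartite graph with parts of sizes $a,b\geq 1$. Every $n$-vertex graph with no bi-induced copy of $H$ has a homogeneous set on at least $n^{c/(a+\log b)^3}$ vertices.
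\end{corollary}

We also obtain a statement about edge densities. The fact that $\epsilon$ enters polynomially is due to Nguyen, Scott, and Seymour \cite{NSS}. What is new is that the degree of the polynomial is polynomial in $d$.

\begin{corollary}\label{cor:density}
There is an absolute constant $c'$ with the following property. If $d\geq 1$ and $0<\epsilon\leq 1/2$, then every $n$-vertex graph of VC-dimension at most $d$ has a set $S$ of at least $\epsilon^{c'd^3}n$ vertices that spans at most $\epsilon\binom{|S|}{2}$ or at least $(1-\epsilon)\binom{|S|}{2}$ edges.
\end{corollary}

Erd\H{o}s and Hajnal \cite{EH} proved that forbidding any fixed induced subgraph forces a homogeneous set of size $e^{\Omega(\sqrt{\log n})}$. Erd\H{o}s, Hajnal, and Pach \cite{EHP} showed that it forces a biclique of polynomial size in the graph or in its complement. For bounded VC-dimension, Fox, Pach, and Suk \cite{FPS} obtained homogeneous sets of size $e^{(\log n)^{1-o(1)}}$. Polynomial bounds were known earlier for semi-algebraic graphs, by Alon, Pach, Pinchasi, Radoi\v{c}i\'c, and Sharir \cite{APPRS}, and for stable graphs, by Malliaris and Shelah \cite{MS}.\\

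Our proof builds on several of these papers. As in \cite{FPS}, we use Haussler's packing lemma to produce disjoint sets that are pairwise almost complete or almost anticomplete, and we build cographs recursively. The basic dichotomy comes from \cite{NSS}: either such sets can be made exactly complete or anticomplete, or some outside vertex splits many of them, and then they carry a simpler graph to which induction applies. We also use the container method of Kleitman and Winston \cite{KW}, in the spirit of the work of Buci\'c, Fox, and Pham \cite{BFP}.

The simpler graph lives on the classes of the packing lemma. If one keeps these classes as the new sets, then each step of the induction divides the exponent by about $d$. We use the classes only to show that a {\it random sample} of vertices induces a simpler graph, and then we discard them. The container method turns the cographs found in such samples into sets that are much larger than the classes. We apply this only to small samples, inside the sets already constructed. As a result, each step of the induction {\it adds} $O(d^2)$ to the reciprocal of the exponent.\\

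Section \ref{sec:lemmas} contains the definitions and the lemmas on families of disjoint sets. The induction is carried out in Section \ref{sec:proofs}, where we also deduce Theorem \ref{thm:main} and the corollaries. Section \ref{sec:remarks} lists what remains open.

\section{Notation, definitions, and preliminary lemmas}\label{sec:lemmas}

Graphs are finite and simple, and logarithms are natural. Throughout this section, $d\geq 1$ is an integer and $G$ is a graph of VC-dimension at most $d$.

A set $T$ is {\it externally shattered} if each of its subsets equals $N(x)\cap T$ for some vertex $x\notin T$. Let $s(G)$ be the largest size of such a set, so that $s(G)\leq d$. Neither $s(G)$ nor the VC-dimension increases when we pass to an induced subgraph. A vertex $v\notin A$ is {\it mixed} on a set $A$ if it has both a neighbour and a non-neighbour in $A$.\\

For $S\subseteq V(G)$, let $f(S)$ be the largest number of vertices in an induced cograph in $G[S]$, and write $f(G)=f(V(G))$. We use the following standard facts. Cographs are closed under taking induced subgraphs and under substituting a cograph for a vertex. They are perfect, so a cograph on $\ell$ vertices has a homogeneous set of size at least $\sqrt{\ell}$. Each is described by a plane binary tree with $\ell$ leaves whose inner nodes are labelled ``union'' or ``join''. Thus there are at most $8^{\ell-1}$ cographs on $\ell$ vertices, up to isomorphism.\\

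A {\it blockade of length $k$} is a sequence $B_1,\dots,B_k$ of disjoint non-empty vertex sets, called {\it blocks}, together with a cograph $J$ on $[k]$, called its {\it pattern}. It has {\it width at least $w$} if every block has at least $w$ vertices. A pair $x\in B_i$, $y\in B_j$ with $i\neq j$ is {\it wrong} if exactly one of $xy\in E(G)$ and $ij\in E(J)$ holds. A blockade is {\it pure} if it has no wrong pairs. For a pure blockade, substitution gives
\begin{equation}\label{eq:pure}
f(G)\geq f(B_1)+\dots+f(B_k).
\end{equation}
For $k\geq 2$, a {\it $(k,w)$-frame} is a blockade of length $k$ and width at least $w$ with at most $k^{-14}|B_i||B_j|$ wrong pairs between any two blocks $B_i,B_j$.

A {\it random transversal} of a family of disjoint non-empty sets consists of one vertex from each set, chosen uniformly and independently. A random transversal $X$ of a frame of length $k$ contains at most $k^{-12}$ wrong pairs in expectation. Deleting one vertex from each wrong pair leaves a cograph, so
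\begin{equation}\label{eq:transversal}
\EE f(X)\geq k-k^{-12}, \qquad\text{and in particular}\qquad f(G)\geq k .
\end{equation}

The main outside tool is the following result of Haussler \cite{H}.

\begin{lemma}[Packing Lemma]\label{lem:haussler}
Let $\F$ be a family of subsets of a finite set with a probability measure $\mu$, and let $0<\delta\leq 1$. If $\F$ has VC-dimension at most $d$ and $\mu(F\triangle F')>\delta$ for all distinct $F,F'\in\F$, then $|\F|\leq e(d+1)(2e/\delta)^d$.
\end{lemma}

\begin{lemma}\label{lem:classes}
Let $\mu$ be a probability measure on $V(G)$ and $0<\delta\leq 1/60$. Then $V(G)$ can be partitioned into at most $\delta^{-2d}$ classes so that $\mu(N(x)\triangle N(x'))\leq\delta$ whenever $x$ and $x'$ are in the same class.
\end{lemma}

\begin{proof}
Take a maximal set of vertices whose neighbourhoods are at pairwise distance more than $\delta/2$, and assign each vertex to a member of this set at distance at most $\delta/2$. By Lemma \ref{lem:haussler}, the number of classes is at most $e(d+1)(4e/\delta)^d\leq (8e^2/\delta)^d\leq\delta^{-2d}$.
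\end{proof}

The next lemma turns information about random transversals into a frame.

\begin{lemma}[Rounding Lemma]\label{lem:rounding}
Let $M,K\geq 2$ be integers. Consider a family of at most $M$ disjoint non-empty sets $A_i$, each of size at least $w$, whose random transversal $X$ satisfies $\EE f(X)>K-1/2$. Then the union of these sets contains a $(K,wM^{-44d})$-frame.
\end{lemma}

\begin{proof}
Let $\mu$ be the average of the uniform distributions on the sets $A_i$. Apply Lemma \ref{lem:classes} with $\delta=M^{-20}$ to obtain at most $M^{40d}$ classes. Let $x_i$ be the vertex of $X$ in $A_i$, and let $B_i$ be the intersection of $A_i$ with the class of $x_i$. The probability that $|B_i|<M^{-40d-4}|A_i|$ is at most $M^{-4}$.

For $i\neq j$, let $e_{ij}$ be the proportion of pairs in $B_i\times B_j$ whose adjacency differs from that of $x_ix_j$. To bound its expectation, choose $x_i'$ uniformly from $B_i$, independently for each $i$. Then $x'_i$ is uniform on $A_i$, and the pairs $(x_i,x_i')$ are independent for different $i$. Each of the events
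$$x_j\in N(x_i)\triangle N(x_i') \qquad\text{and}\qquad x_i'\in N(x_j)\triangle N(x_j')$$
therefore has probability at most $M\delta$. If neither occurs, then $x_ix_j$ and $x_i'x_j'$ have the same adjacency. So $\EE e_{ij}\leq 2M^{-19}$, and $e_{ij}>M^{-14}$ with probability at most $2M^{-5}$.

Thus, with probability at least $1-2M^{-3}$, all sets $B_i$ have size at least $wM^{-44d}$ and all $e_{ij}$ are at most $M^{-14}$. As $f(X)\leq M$, the remaining outcomes contribute at most $2M^{-2}\leq 1/2$ to $\EE f(X)$. Hence some outcome has these two properties and also $f(X)\geq K$. Choose $K$ of the vertices $x_i$ that induce a cograph. Since $K\leq M$, the corresponding sets $B_i$ form the required frame, with this cograph as the pattern.
\end{proof}

It is essential that the width in the next lemma is inversely proportional to the {\it first} power of $m$.

\begin{lemma}[Sampling Lemma]\label{lem:sampling}
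Let $U\subseteq V(G)$, let $2\leq p\leq m\leq |U|$ be integers, and put $\Lambda=\log(120mp)$. Suppose that at least half of the $m$-element subsets $S$ of $U$ satisfy $f(S)\geq p$. Then $U$ contains a $\big(K,\,|U|/(120mp^{45d})\big)$-frame for every integer $K$ with $2\leq K\leq p/(2\Lambda^3)$.
\end{lemma}

\begin{proof}
Let $u=|U|$. By double counting, at least $\frac12\binom{u}{p}/\binom{m}{p}\geq\frac12(u/m)^p$ of the $p$-element subsets of $U$ induce a cograph. So some cograph $J$ on $[p]$ has at least $(u/(8m))^p$ induced copies in $U$. By considering a random partition, we find disjoint sets $U_1,\dots,U_p\subseteq U$ such that at least
\begin{equation}\label{eq:copies}
\left(\frac{u}{8mp}\right)^p
\end{equation}
tuples $(x_1,\dots,x_p)\in U_1\times\dots\times U_p$ contain no wrong pair with respect to $J$. Call these tuples {\it copies}.

Put $\tau=e^{-\Lambda}=1/(120mp)$ and $\Delta=\Lambda(\Lambda+1)$, and fix an ordering of $U$. Given a copy $(x_1,\dots,x_p)$, we run the following procedure. At the start, $A_i=U_i$ for all $i$, and no index is marked. An index $i$ is {\it active} if it is unmarked and $|A_i|\geq\tau u$. For an active $i$ and $z\in A_i$, the {\it degree} of $z$ is the sum, over all active $j\neq i$, of the proportion of vertices of $A_j$ that form a wrong pair with $z$. As long as some such $z$ has degree at least $\Delta$, take the first one, say $z\in A_i$, and do the following.
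\begin{itemize}
\item If $z\neq x_i$, delete $z$ from $A_i$.
\item If $z=x_i$, mark $i$, and delete from each $A_j$ with $j$ active all vertices that form a wrong pair with $z$.
\end{itemize}
The procedure terminates, and $x_i\in A_i$ holds throughout. The whole run is determined by the vertices $x_i$ whose indices get marked.

Fix $j$, and consider the proportions deleted from $A_j$ in the marking steps during which $j$ is active. Before the last such step we still have $|A_j|\geq\tau u$, so the earlier proportions add up to at most $\Lambda$, and all of them add up to at most $\Lambda+1$. Each marking step deletes proportions with sum at least $\Delta$. Hence at most $p(\Lambda+1)/\Delta=p/\Lambda$ indices get marked.

Suppose that every run ends with fewer than $p/\Lambda$ active indices. We can specify a copy by choosing the marked indices, the corresponding vertices, and then the other vertices $x_i$ from the final sets $A_i$. At least $p-2p/\Lambda$ of these last choices are from sets of size less than $\tau u$. So the number of copies is at most
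$$2^pu^p\tau^{p-2p/\Lambda}=(2e^2\tau u)^p<\left(\frac{u}{8mp}\right)^p,$$
contrary to (\ref{eq:copies}).

Thus some run ends with at least $p/\Lambda$ active indices. The corresponding sets $A_i$ have size at least $\tau u$, and all their vertices have degree less than $\Delta$. In a random transversal $X$ of these sets, the graph of wrong pairs has expected average degree at most $\Delta$. An independent set in this graph induces a cograph in $G$. By Tur\'an's theorem and Jensen's inequality,
$$\EE f(X)\geq\frac{p}{\Lambda(1+\Delta)}\geq\frac{p}{2\Lambda^3}.$$
Now apply Lemma \ref{lem:rounding} with $M=p$.
\end{proof}

Given a frame $B_1,\dots,B_k$, call a non-empty set $A\subseteq B_i$ {\it quiet} if, for each $j\neq i$, at most $k^{-5}|B_j|$ vertices of $B_j$ are mixed on $A$.

\begin{lemma}[Extension Lemma]\label{lem:extension}
Let $B_1,\dots,B_k$ be a frame, let $2\leq L\leq k$ be an integer, and let $w_1\in(0,\infty]$ and $w_2>0$. Suppose that, for every $i$, each $U\subseteq B_i$ with $|U|\geq|B_i|/2$ contains a quiet set of size at least $w_1$ or an $(L,w_2)$-frame. Then there are non-negative integers $k_1,k_2$ with $k_1+k_2=k$ such that $B_1\cup\dots\cup B_k$ contains
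\begin{enumerate}[label=(\roman*)]
\item a pure blockade of length $k_1$ and width at least $w_1$, and
\item a $(K,w_2k^{-88d})$-frame for every integer $K$ with $2\leq K<k_2(L-L^{-12})+1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Wrong pairs are always taken with respect to the given frame. We delete vertices as we go, but $B_j$ continues to denote the original block. First delete from each $B_i$ every vertex that forms wrong pairs with more than $k^{-10}|B_j|$ vertices of some other block $B_j$. This removes at most $k\cdot k^{-4}|B_i|=k^{-3}|B_i|$ vertices.

Now process $i=1,\dots,k$ in order. Inside what remains of $B_i$, select either a quiet set of size at least $w_1$ or the $L$ blocks of an $(L,w_2)$-frame. For each selected set $A$ and each $j>i$, delete from $B_j$ the vertices that form wrong pairs with more than $k^{-5}|A|$ vertices of $A$. By the first deletion, there are at most $k^{-5}|B_j|$ of them. If we selected a quiet set $A$, delete also the at most $k^{-5}|B_j|$ vertices of $B_j$ that are mixed on $A$. Each step removes at most $k^{-4}|B_j|$ vertices from $B_j$. So no block loses more than a $2k^{-3}\leq 1/4$ proportion of its vertices, and the selection is always possible.

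Let $k_1$ and $k_2$ be the numbers of steps in which we selected a quiet set and a frame, respectively. If a quiet set $A$ is selected, then a surviving vertex of a later block is not mixed on $A$ and does not form wrong pairs with all of $A$. So it forms no wrong pair with $A$ at all. This proves (i).

For (ii), let $X$ be a random transversal of all blocks of the $k_2$ selected frames. There are at most $k^2$ such blocks, and between two that lie in different sets $B_i$, the proportion of wrong pairs is at most $k^{-5}$. So $X$ contains at most $\frac12k^4\cdot k^{-5}\leq 1/4$ wrong pairs in expectation. Take a largest cograph in each $X\cap B_i$, and delete one vertex from each wrong pair. By substitution, what remains is a cograph. Applying (\ref{eq:transversal}) to each selected frame, we get $\EE f(X)\geq k_2(L-L^{-12})-1/4$. Lemma \ref{lem:rounding} with $M=k^2$ completes the proof.
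\end{proof}

\begin{lemma}[Squaring Lemma]\label{lem:squaring}
Let $U\subseteq V(G)$, let $\ell\geq2$ be an integer, and let $\gamma,w_0>0$. Suppose that each $U'\subseteq U$ with $|U'|\geq w_0$ contains an $(\ell,|U'|\ell^{-\gamma})$-frame. For an integer $r\geq0$, put $L=\ell^{2^r}$ and $\gamma_r=\gamma+45dr$. Then each $U'\subseteq U$ with $|U'|\geq w_0L^{\gamma_r}$ contains an $(L,|U'|L^{-\gamma_r})$-frame.
\end{lemma}

\begin{proof}
We use induction on $r$. The case $r=0$ follows from the assumption. Suppose that the statement holds for $r$, and let $|U'|\geq w_0(L^2)^{\gamma_{r+1}}$. Take an $(L,|U'|L^{-\gamma_r})$-frame in $U'$. A subset of a block containing at least half of its vertices has size at least $w_0L^{\gamma_r}$, so it contains an $(L,\frac12|U'|L^{-2\gamma_r})$-frame. Apply Lemma \ref{lem:extension} with $k=L$ and $w_1=\infty$, so that $k_2=L$. We obtain a frame of length $L^2$ and width at least
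$$\tfrac12|U'|L^{-2\gamma_r-88d}\geq|U'|(L^2)^{-\gamma_{r+1}}.\qedhere$$
\end{proof}

The last lemma provides the short frames from which the induction starts.

\begin{lemma}\label{lem:start}
Let $k=2^{2^r}$, where $r$ is an integer with $0\leq r\leq 36d$. If $G$ has $n\geq k^{2000d^2}$ vertices, then it contains a $(k,nk^{-2000d^2})$-frame.
\end{lemma}

\begin{proof}
A set $U'$ with at least two vertices splits into two parts of size at least $|U'|/3$, and any two vertices induce a cograph. By Lemma \ref{lem:rounding} with $M=K=2$, the set $U'$ contains a $(2,|U'|2^{-46d})$-frame. Apply Lemma \ref{lem:squaring} with $\ell=w_0=2$ and $\gamma=46d$, noting that $\gamma_r+1\leq 2000d^2$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Theorem \ref{thm:main} follows from the case $j=d$ of the following statement.

\begin{proposition}\label{prop}
Let $d\geq1$ and $0\leq j\leq d$ be integers, and put $\Gamma=50000d^2$ and $C_j=(d+j)\Gamma$. If $G$ is an $n$-vertex graph of VC-dimension at most $d$ with $s(G)\leq j$, then $f(G)\geq n^{1/C_j}$.
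\end{proposition}

\begin{proof}
We fix $d$ and use induction on $j$. If $s(G)=0$, then no vertex has both a neighbour and a non-neighbour among the other vertices. So $G$ is complete or edgeless, and $f(G)=n$.

Let $j\geq1$, and write
$$C'=C_{j-1},\qquad C''=C'+\Gamma/2,\qquad C=C_j=C'+\Gamma .$$
These are integers between $d\Gamma$ and $2d\Gamma=10^5d^3$. Suppose that the statement fails for $j$, and let $G$ be a counterexample with the smallest number $n$ of vertices. We shall choose a longest frame that is sufficiently wide. We then find either a pure blockade, which contradicts the choice of $G$, or a longer frame.\\

Put $k_*=2^{2^{36d}}$.\\

{\bf Claim 1.~} $G$ contains a $(k_*,nk_*^{-C''})$-frame.\\

\noindent
As $C''\geq2000d^2$, by Lemma \ref{lem:start} it is enough to show that $n\geq k_*^{2000d^2}$. If $n<2^{2000d^2}$, then $f(G)\geq\min\{n,2\}\geq n^{1/C}$. If $2^{2000d^2}\leq n<k_*^{2000d^2}$, then $k^{2000d^2}\leq n<k^{4000d^2}$ for some $k=2^{2^r}$ with $0\leq r<36d$. In this case Lemma \ref{lem:start} and (\ref{eq:transversal}) give $f(G)\geq k\geq n^{1/C}$. Both conclusions contradict the choice of $G$. This proves Claim 1.\\

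Let $k\geq k_*$ be the largest integer such that $G$ contains a $(k,w)$-frame with $w=nk^{-C''}$, and let $B_1,\dots,B_k$ be such a frame. Put
$$w_1=wk^{-\Gamma/4}=nk^{-C+\Gamma/4}.$$
By (\ref{eq:transversal}) we have $k\leq f(G)<n^{1/C}$, so $w_1\geq1$.

We now set the remaining parameters. Let $N=3000d^3$ and $q=\lceil k^{1/N}\rceil$. Since $2^{36d}\geq10^9d^6\geq2CN$, we have
\begin{equation}\label{eq:q}
q\geq4^{C}\qquad\text{and}\qquad q^{N/2}\leq k\leq q^N .
\end{equation}
Define
$$\ell=q^{16d},\qquad m=(q\ell)^{C'},\qquad w_0=m^{9d}w_1,\qquad \gamma=C'+\Gamma/8+1200d^2 .$$
Then
\begin{equation}\label{eq:m}
k^6\leq q^{16d^2\Gamma}\leq m\leq q^{34d^2\Gamma}.
\end{equation}

The next claim is the only place where we use the assumption $s(G)\leq j$ directly.\\

{\bf Claim 2.~} Let $U'\subseteq B_i$ with $|U'|\geq w_0$, and suppose that $U'$ contains no quiet set of size at least $w_1$. Then there is a set $U''\subseteq U'$ with $|U''|\geq\frac12k^{-6}|U'|\geq m^3$ such that at least half of the $m$-element subsets $S$ of $U''$ satisfy $s(G[S])\leq j-1$.\\

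\noindent
Apply Lemma \ref{lem:classes} with the uniform distribution on $U'$ and $\delta=m^{-4}$, and intersect the classes with $U'$. There are at most $m^{8d}$ classes. Call a class {\it large} if it has at least $w_1$ vertices. The other classes together have at most $m^{8d}w_1\leq|U'|/2$ vertices.

Choose $i'\neq i$ uniformly at random, and then choose $v\in B_{i'}$ uniformly at random. No large class is quiet, so $v$ is mixed on any given large class with probability at least $k^{-6}$. Hence we can fix $v\notin B_i$ such that the union $U''$ of the large classes on which $v$ is mixed satisfies $|U''|\geq\frac12k^{-6}|U'|$. By (\ref{eq:m}) and $w_1\geq 1$, this quantity is at least $m^3$.

For each $x\in U''$, fix a vertex $x'$ in the class of $x$ such that $v$ is adjacent to exactly one of $x$ and $x'$. Call an ordered pair $(x,z)$ of distinct vertices of $U''$ {\it bad} if $z=x'$ or $z\in N(x)\triangle N(x')$. For a given $x$, the number of such $z$ is at most
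$$1+m^{-4}|U'|\leq1+2k^6m^{-4}|U''|\leq3m^{-3}|U''| .$$
So a uniformly random $m$-element subset of $U''$ contains at most $3/m\leq1/2$ bad pairs in expectation. Thus at least half of these subsets contain no bad pair. Let $S$ be one of them.

Suppose that a $j$-element set $T\subseteq S$ is externally shattered in $G[S]$. For each $T'\subseteq T$, there is $x\in S\setminus T$ with $N(x)\cap T=T'$. As $S$ has no bad pair, $x'\notin T$ and $N(x')\cap T=T'$. Both $x$ and $x'$ lie in $B_i$, so they differ from $v$, and exactly one of them is adjacent to $v$. Hence $T\cup\{v\}$ is externally shattered in $G$, contrary to $s(G)\leq j$. This proves Claim 2.\\

{\bf Claim 3.~} Every set $U'$ as in Claim 2 contains an $(\ell,|U'|\ell^{-\gamma})$-frame.\\

\noindent
Let $U''$ be given by Claim 2. By the induction hypothesis for $j-1$, at least half of its $m$-element subsets $S$ satisfy $f(S)\geq m^{1/C'}=q\ell$. We apply Lemma \ref{lem:sampling} with $p=q\ell$. By (\ref{eq:q}) and (\ref{eq:m}),
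$$\Lambda=\log(120mp)\leq68d^2\Gamma\log q\leq C^2\log q\leq(\log q)^3 .$$
Since $\log q\geq50000$, we have $2\Lambda^3\leq q$, and we may take $K=\ell$. The resulting frame has width at least
$$\frac{|U'|}{240\,k^6\,m\,(q\ell)^{45d}} .$$
Here
$$k^6\leq\ell^{1125d^2},\qquad m=\ell^{C'+C'/(16d)}\leq\ell^{C'+\Gamma/8},\qquad 240(q\ell)^{45d}\leq\ell^{49d}.$$
So the denominator is at most $\ell^{\gamma}$, which proves Claim 3.\\

Let $r$ be the integer with $d\leq2^r<2d$, and put $L=\ell^{2^r}$ and $\gamma_r=\gamma+45dr$. As $r\leq d$, we have
\begin{equation}\label{eq:L}
q^{16d^2}\leq L\leq q^{32d^2}\leq k\qquad\text{and}\qquad \gamma_r\leq C'+7500d^2=C''-17500d^2 .
\end{equation}

{\bf Claim 4.~} Every $U\subseteq B_i$ with $|U|\geq|B_i|/2$ contains a quiet set of size at least $w_1$ or an $(L,\frac12wL^{-\gamma_r})$-frame.\\

\noindent
Suppose that $U$ contains no such quiet set. By Claim 3, it satisfies the assumption of Lemma \ref{lem:squaring}. Since $|U|\geq w/2$, it remains to check that $w\geq2w_0L^{\gamma_r}$. By (\ref{eq:q}), (\ref{eq:m}), (\ref{eq:L}), and $\gamma_r\leq2d\Gamma$,
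$$\frac{2w_0L^{\gamma_r}}{w_1}=2m^{9d}L^{\gamma_r}\leq q^{1+306d^3\Gamma+64d^3\Gamma}\leq q^{375d^3\Gamma}=q^{N\Gamma/8}\leq k^{\Gamma/4}=\frac{w}{w_1}.$$
This proves Claim 4.\\

Now apply Lemma \ref{lem:extension} to $B_1,\dots,B_k$ with $w_2=\frac12wL^{-\gamma_r}$. One of the numbers $k_1,k_2$ is at least $k/2$.

Suppose first that $k_1\geq k/2$. Then $G$ has a pure blockade of length at least $k/2$ and width at least $w_1$. Each block $A$ is a proper subset of $V(G)$, so $f(A)\geq|A|^{1/C}$ by the minimality of $G$. By (\ref{eq:pure}) and $k\geq4^C$,
$$f(G)\geq\frac k2\,w_1^{1/C}=\frac12k^{\Gamma/(4C)}n^{1/C}\geq n^{1/C},$$
a contradiction.

Suppose next that $k_2\geq k/2$, and let $K=\lceil kL/4\rceil$. Then $k<K\leq k(L-1)/2$, so $G$ contains a frame of length $K$ and width at least
$$\tfrac12\,nk^{-C''}L^{-\gamma_r}k^{-88d}.$$
By (\ref{eq:q}) and (\ref{eq:L}), we have $k^{88d}\leq L^{16500d^2}$ and $2\cdot4^{C''}\leq q^2\leq L$. Together with the bound on $\gamma_r$ in (\ref{eq:L}), this gives
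$$2L^{\gamma_r}k^{88d}\leq(L/4)^{C''}.$$
So the width is at least $n(kL/4)^{-C''}\geq nK^{-C''}$. This contradicts the maximality of $k$ and finishes the proof of the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A graph $G$ of VC-dimension at most $d$ has $s(G)\leq d$. As $C_d=10^5d^3$, Proposition \ref{prop} gives the required cograph. It has a homogeneous set of size at least $f(G)^{1/2}$.

For the upper bound on $\eta(d)$, let $h=\lceil d/2\rceil\geq2$, and consider the binomial random graph on $n$ vertices with edge probability $n^{-2/h}$. The expected number of copies of $K_{h,h}$ is at most $1/(h!)^2\leq1/4$. With probability tending to $1$, the independence number is at most $3n^{2/h}\log n$. So for large $n$ there is a $K_{h,h}$-free graph in which all homogeneous sets have size at most $3n^{4/d}\log n$. Its VC-dimension is at most $d$, because any $h$ vertices of a shattered set of size $d+1$ have at least $2^{d+1-h}\geq h$ common neighbours.
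\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:H}]
Let $t=\lceil\log_2(a+b)\rceil$. Suppose that $G$ has a shattered set of size $a+t$, and let $A$ consist of $a$ of its vertices. Every subset of $A$ equals $N(x)\cap A$ for at least $2^t\geq a+b$ vertices $x$, and at least $b$ of these lie outside $A$. So we can greedily choose a set $B$ such that $A,B$ is a bi-induced copy of $H$. Thus a graph with no such copy has VC-dimension less than $a+t=O(a+\log b)$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:density}]
Let $C=10^5d^3$, and let $K$ be the smallest number of the form $2^{2^r}$ that is at least $\epsilon^{-4}$. Then $K\leq\epsilon^{-8}$. We find a suitable set with at least $nK^{-3C}\geq\epsilon^{24C}n$ vertices. If $n\leq K^{3C}$, a single vertex will do, so assume that $n>K^{3C}$.

We claim that there is a $(K,nK^{-3C})$-frame. For $r\leq36d$, this follows from Lemma \ref{lem:start}. For $r>36d$, apply Lemma \ref{lem:sampling} to the whole vertex set with $p=K^2$ and $m=K^{2C}$. Its assumption holds by Theorem \ref{thm:main}. We have $\Lambda\leq3C\log K$ and $\log K\geq C$, so $2\Lambda^3\leq K$. The width obtained is at least $n/(120K^{2C+90d})\geq nK^{-3C}$, as claimed.

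The pattern of this frame has a homogeneous set of size at least $\sqrt K\geq\epsilon^{-2}$. From each of the corresponding blocks, choose a uniformly random subset of size $\lceil nK^{-3C}\rceil$, and let $S$ be the union of these subsets. Among the pairs in $S$, the proportion lying inside a block is at most $\epsilon^2$, and the expected proportion of wrong pairs is at most $K^{-14}$. The remaining pairs are all edges or all non-edges. Since $\epsilon^2+K^{-14}\leq\epsilon$, some choice of $S$ is as required.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

We have shown that $1/\eta(d)$ grows polynomially in $d$, with degree between $1$ and $3$. We did not determine the degree, and it is natural to ask whether $\eta(d)=\Theta(1/d)$. One factor $d$ in our bound is the number of steps of the induction. The cost $O(d^2)$ of each step arises as follows. The quiet sets in Claim 2 are smaller than the blocks by a factor $m^{\Theta(d)}$, and we can afford this only if the frames of Claim 3 have length $k^{O(1/d^2)}$. Each of these short frames costs a fixed power of $k$ in width.\\

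Theorem \ref{thm:main} also applies to graphs defined geometrically. Suppose that the vertices are points of $\RR^D$, and that adjacency is determined by the signs of $t$ polynomials of degree at most $\Delta$ in the coordinates of the two points. Standard bounds on the number of sign patterns, see Warren \cite{W}, show that the VC-dimension is $O(D\log(2t\Delta))$. So there is a homogeneous set of size $n^{\eta}$ with $1/\eta=O(D^3\log^3(2t\Delta))$, which is polylogarithmic in both the number of polynomials and their degree.\\

Finally, our argument does not improve the number of edges in the induced Tur\'an problem. In particular, we do not know whether the bound $o(n^{2-1/d})$ of \cite{JP} and \cite{AZ} can be replaced with $O(n^{2-1/d-\delta})$ for some $\delta>0$. This would be in line with the conjecture of Conlon and Lee \cite{CL}.

\end{document}
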